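\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[textwidth=15cm,textheight=22cm,centering]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cM}{\mathcal M}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\eps}{\varepsilon}
\newcommand{\pa}{\partial}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\tr}{tr}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{definition}
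\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Dynamics of phase separation]{Dynamics of phase separation for a competing Bose gas: from the many-body Schr\"odinger equation to a free boundary problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Phase separation, Schr\"odinger systems, free boundary, thermodynamic limit, modulated energy.}

\begin{document}

\begin{abstract}
We derive the law of motion of two segregated Bose--Einstein condensates from the linear $N$-body Schr\"odinger equation. When the repulsion between the species is strong, the gas stays condensed and segregated, and follows the free boundary problem
\[
i\pa_tu_j=-\Delta u_j+g_j|u_j|^2u_j\ \text{ in }\Omega_j(t),\qquad
u_1=u_2=0,\quad |\nabla u_1|=|\nabla u_2|\ \text{ on }\Gamma(t),
\]
for as long as its solution is regular. The result holds for a class of inverse-power potentials, in a range of scalings which starts just beyond the Gross--Pitaevskii regime and includes the thermodynamic limit, with fixed density and a fixed pair potential. We also prove local existence for the limit problem.
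\end{abstract}
\maketitle

\section{Introduction}

A mixture of two Bose--Einstein condensates is commonly modelled by the system
\begin{equation}\label{GP}
\begin{cases}
i\pa_t\psi_1=-\Delta\psi_1-\mu_1|\psi_1|^2\psi_1-\beta|\psi_2|^2\psi_1\\
i\pa_t\psi_2=-\Delta\psi_2-\mu_2|\psi_2|^2\psi_2-\beta|\psi_1|^2\psi_2,
\end{cases}
\end{equation}
where $\beta<0$ means that the species compete. For $\mu_1=\mu_2=\mu>0$ and $\beta\le-\mu$, Bartsch and Soave \cite{BS} found infinitely many positive standing waves in $\R^3$ with equal prescribed masses. They showed that as $\beta\to-\infty$ the profiles converge to segregated pairs $(w^+,w^-)$, with
\begin{equation}\label{stat}
-\Delta w-\lambda_1w^++\lambda_2w^-=\mu w^3.
\end{equation}
This is one instance of a large theory of phase separation; see \cite{CL,CLLL,DWZ,NTTV,SZ,TT}. That theory concerns equilibria and gradient flows. It also takes \eqref{GP} as its starting point, although the derivations of \eqref{GP} from quantum mechanics keep $\beta$ fixed. It thus leaves two basic questions. How do segregated condensates move? And does the gas itself follow this motion?

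We answer both for regular interfaces, when the self-interactions are repulsive or absent. We work on the torus $\T:=\R^3/\mathbb Z^3$. With $g_j=-\mu_j$, the law of motion is
\begin{equation}\label{FB}
\begin{cases}
i\pa_tu_j=-\Delta u_j+g_j|u_j|^2u_j&\text{in }\Omega_j(t),\quad j=1,2,\\
u_1=u_2=0,\quad|\nabla u_1|=|\nabla u_2|&\text{on }\Gamma(t),
\end{cases}
\end{equation}
and the interface $\Gamma(t)$ is one of the unknowns. The problem is nonlinear even if $g_1=g_2=0$. Equation \eqref{stat} describes its standing waves $(e^{-i\lambda_1t}w^+,e^{-i\lambda_2t}w^-)$.

\begin{definition}
A pair $u=(u_1,u_2):\T\to\mathbb C^2$ is \emph{regular} if the sets $\Omega_j:=\{u_j\ne0\}$ are nonempty, open and disjoint, $\Gamma:=\T\setminus(\Omega_1\cup\Omega_2)=\pa\Omega_1=\pa\Omega_2$ is a smooth surface, $u_j\in C^\infty(\overline{\Omega}_j)$, and $|\nabla u_1|=|\nabla u_2|>0$ on $\Gamma$. A \emph{regular family} consists of regular pairs $u(t)$, $t\in[0,T]$, such that $\Gamma(t)$ moves by a smooth isotopy and $u_j$ is smooth on the closure of $Q_j:=\{(t,x):x\in\Omega_j(t)\}$. A \emph{regular solution} is a regular family satisfying \eqref{FB}.
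\end{definition}

The gas consists of $N=N_1+N_2$ particles, labelled by two index sets $I_1,I_2$, with $N_j/N\to m_j>0$. A \emph{state} is a unit vector $\Psi\in L^2(\T^N)$ which is symmetric in each of the two groups of variables. The Hamiltonian is the form sum
\begin{equation}\label{H}
H_N=-\sum_{k=1}^N\Delta_k+\frac1N\sum_{j=1,2}\ \sum_{\substack{k,l\in I_j\\k<l}}v_{j,N}(x_k-x_l)+\sum_{k\in I_1}\sum_{l\in I_2}W_N(x_k-x_l),
\end{equation}
where $v_{j,N}$ and $W_N$ are the periodizations of $\ell_N^{-3}v_j(x/\ell_N)$ and $\eps_N^{-2}W(x/\eps_N)$. We assume:
\begin{itemize}
\item[(H1)] $W\in C^1(\R^3\setminus\{0\})$ and $v_1,v_2\in C^1(\R^3)$ are even and nonnegative, and $\liminf_{x\to0}W>0$. For some $p>3$, each $f\in\{W,v_1,v_2\}$ satisfies $|x||\nabla f(x)|\le Cf(x)$, and $f(x)\le C|x|^{-p}$ for $|x|\ge1$.
\item[(H2)] $N^{-1}\ll\ell_N\ll N^{-1/3}$ and $N^{-1}\ll\eps_N\ll N^{-1/(p-2)}$.
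\end{itemize}
Examples are $W=|x|^{-12}$ and $W=(1+|x|^6)^{-1}$, and $v_j=0$ is allowed. The coupling $|\beta|$ in \eqref{GP} corresponds to a multiple of $N\eps_N$. Hence $\eps_N=1/N$ would be the Gross--Pitaevskii scaling, while under (H2) the coupling diverges, possibly like a power of $N$.

Let $\mathsf h$ be the quadratic form of $H_N$, let $g_j:=\int_{\R^3}v_j$, and let
\[
E(u):=\sum_j\int_\T|\nabla u_j|^2+\frac{g_j}2|u_j|^4.
\]
Given a state $\Psi$, we write $\gamma_j[\Psi]$ for the one-particle density matrix of species $j$, normalized to have trace $N_j/N$. We write $\E$ for the expectation with respect to $|\Psi|^2$, and set
\[
\nu_j:=\frac1N\sum_{k\in I_j}\delta_{x_k},\qquad \mathbf J_k:=\Im(\overline\Psi\,\nabla_k\Psi).
\]
States $\Psi_N^0$ are \emph{well prepared} for a pair $u^0$ if $\gamma_j[\Psi_N^0]\to|u_j^0\rangle\langle u_j^0|$ in trace norm for $j=1,2$, and $\mathsf h(\Psi_N^0,\Psi_N^0)/N\to E(u^0)$. No rate of convergence is required.

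\begin{theorem}\label{thm:main}
Assume (H1) and (H2), and let $u$ be a regular solution of \eqref{FB} on $[0,T]$ with $\int|u_j|^2=m_j$. Well prepared states $\Psi_N^0$ for $u(0)$ exist. For any such states, the solutions $\Psi_N(t)=e^{-itH_N}\Psi_N^0$ satisfy the following as $N\to\infty$, uniformly in $t\in[0,T]$.
\begin{itemize}
\item[($i$)] For every $\varphi\in C(\T)$ and $j=1,2$,
\[
\E\Big|\int\varphi\,d\nu_j-\int\varphi|u_j(t)|^2\Big|^2\to0,\qquad
\frac1N\sum_{k\in I_j}\int\varphi(x_k)\mathbf J_k\to\int\varphi\,\Im(\bar u_j\nabla u_j)(t).
\]
\item[($ii$)] If $\Omega_j(0)$ is connected, then $\gamma_j[\Psi_N(t)]\to|u_j(t)\rangle\langle u_j(t)|$ in trace norm.
\end{itemize}
\end{theorem}

The limit does not depend on $W$. The case $\eps_N\sim N^{-1/3}$, $v_j=0$ is a quantum version of the Widom--Rowlinson fluid \cite{WR}, whose Hamiltonian contains no small parameter.

\begin{corollary}[Thermodynamic limit]\label{cor}
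Let $W$ satisfy (H1) with $p>5$. On the torus of side $L$, with $N/L^3\to\varrho\in(0,\infty)$, consider
\[
\mathbb H=-\sum_k\Delta_k+\sum_{k\in I_1}\sum_{l\in I_2}\sum_{n\in\mathbb Z^3}W(x_k-x_l+Ln).
\]
If lengths are measured in units of $L$, then Theorem \ref{thm:main} holds for the evolution $e^{-iL^2t\mathbb H}$, with $g_1=g_2=0$.
\end{corollary}

Our second theorem provides the solutions to which these results apply. We call a regular pair \emph{compatible} if it is the initial value of a regular family satisfying the equations in \eqref{FB} up to errors that vanish to infinite order at $t=0$. This is the usual necessary condition for smooth solvability of an initial-boundary value problem.

\begin{theorem}\label{thm:ex}
Let $g_1,g_2\in\R$.
\begin{itemize}
\item[($i$)] Every compatible pair is the initial value of a regular solution on some interval $[0,T]$. If $g_1,g_2\ge0$, the regular solution is unique.
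\item[($ii$)] Let $u^0$ be a regular pair and let $c\in C^\infty(\Gamma,\R)$. There are compatible pairs with the same interface and the same masses, arbitrarily close to $u^0$ in $C^1(\overline\Omega_1)\times C^1(\overline\Omega_2)$, for which the interface starts with normal speed $c$.
\end{itemize}
\end{theorem}

\begin{remark}
Theorem \ref{thm:main} gives no rate, and it says nothing after a vortex has formed or the interface has degenerated. It does not cover hard spheres, or self-interactions at the endpoint $\ell_N=1/N$. Nor does it cover the attractive self-interactions of \cite{BS}, for which the energy per particle is not bounded below uniformly in $N$. The existence statements of Theorem \ref{thm:ex} hold for both signs.
\end{remark}

Let us compare these results with the literature. The time-dependent Gross--Pitaevskii equation was derived by Erd\H os, Schlein and Yau \cite{ESY} and by Pickl \cite{Pi}. Mixtures are treated in \cite{MO,Ol} for the dynamics and in \cite{MNO} for the ground state, always with bounded effective couplings. Euler equations have been obtained from bosonic dynamics in joint mean-field and semiclassical limits \cite{CSWZ,GoPa,Ro}, and \cite{HD} studies weakly interacting bosons when the thermodynamic limit is followed by a high-density limit. At fixed density and fixed potential, Nachtergaele and Yau \cite{NY} derived the Euler equations under unproved ergodicity and cutoff hypotheses. We know of no earlier unconditional derivation of a nonlinear macroscopic evolution for a three-dimensional continuum quantum gas in that regime, and of no earlier derivation of \eqref{FB} from particles. What makes fixed density accessible here is segregation itself. Unlike particles meet only near the interface, so the energy per particle in Corollary \ref{cor} is of order $L^{-2}$.

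The usual derivations estimate the interaction directly, with constants that blow up with $|\beta|$. We use instead a modulated energy, in the tradition of \cite{Br,GoPa} and of the relative energy for Korteweg fluids \cite{GLT}. It is built from three quantities: the energy, the local masses, and the total momentum tested against a \emph{single} vector field $V$ which transports both limit densities. The large force between the species then appears only through $(V(x)-V(y))\cdot\nabla W_N(x-y)$, which is bounded by a multiple of $W_N$.

Two difficulties remain. First, the phases slip along the interface, so $V$ cannot agree with both velocities. We correct one velocity by a curl, and control the resulting indefinite term through the irrotationality of quantum currents, in a form close to \cite{AM}. Second, we do not estimate the time derivative of the modulated energy at finite $N$. We observe that the modulated energy \emph{minus a small multiple of its derivative} is again the energy of a repulsive Bose gas. A static lower bound, based on the quantum de Finetti theorem, then gives the Gronwall inequality in the limit.

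\medskip
\noindent\textbf{Structure of the paper.} Section \ref{sec:prel} fixes the notation and proves the microscopic balance laws. Section \ref{sec:mod} studies the modulated energy of segregated pairs, and Section \ref{sec:low} connects it with the gas. Regular solutions are constructed in Section \ref{sec:ex}, which is independent of Sections \ref{sec:mod} and \ref{sec:low}. Section \ref{sec:end} concludes the proofs.

\section{Notation and preliminaries}\label{sec:prel}

We write $\|\cdot\|_q$ for the norm of $L^q$ and $\|\cdot\|$ for the norm of $H^1$. The kernel $G$ of $(1-\Delta)^{-3}$ on $\T$ is of class $C^2$. We set $\|f\|_{-3}^2:=\int f\,G*f$, so that
\begin{equation}\label{G}
\|\nabla G*f\|_\infty\le C\|f\|_{-3}\le C\|f\|_1.
\end{equation}
We fix $\chi\in C_c^\infty(-1,1)$ equal to $1$ near $0$. For a vector field $V$, the symmetric part of its Jacobian matrix is denoted by $S$.

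\subsection*{Hydrodynamic variables}
Let $u$ be a regular family, and set
\[
w:=|u_1|-|u_2|,\qquad\rho_j:=|u_j|^2.
\]
On $\overline Q_j$, the function $u_j$ is the product of a defining function of the interface and a smooth function without zeros. Hence $w$ and the unimodular function $s_j:=u_j/w$ are smooth on $\overline Q_j$. The condition $|\nabla u_1|=|\nabla u_2|$ says that $w\in C^1([0,T]\times\T)$. The derivatives of the phase,
\[
b_j:=-i\bar s_j\nabla s_j,\qquad\vartheta_j:=-i\bar s_j\pa_ts_j,
\]
are real. We extend them arbitrarily to smooth real functions on $[0,T]\times\T$, and we put $q_j:=\vartheta_j+|b_j|^2+g_j\rho_j$. If $u$ is a solution, then in $\overline Q_j$
\begin{equation}\label{mad}
\pa_tw+2b_j\cdot\nabla w+w\dv b_j=0,\qquad\Delta w=q_jw,\qquad\pa_tb_j=\nabla\vartheta_j,\qquad\curl b_j=0.
\end{equation}
The first equation shows that $b_1\cdot\nabla w=b_2\cdot\nabla w$ on $\Gamma(t)$.

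\subsection*{Balance laws}
Let $U_{kl}$ be the potential acting between particles $k$ and $l$ in \eqref{H}. Applying (H1) to each term of the periodization, we find for every Lipschitz vector field $V$ on $\T$
\begin{equation}\label{soft}
|(V(x)-V(y))\cdot\nabla U_{kl}(x-y)|\le C\operatorname{Lip}(V)\,U_{kl}(x-y),
\end{equation}
with $C$ independent of $N$. In a sum over $k$, one-particle coefficients are evaluated at $x_k$.

\begin{lemma}\label{lem:bal}
Let $\Psi(t)=e^{-itH_N}\Psi^0$ have finite energy. Let $y$ be a real Lipschitz function on $[0,T]\times\T^N$, and let $V$ and $\dv V$ be Lipschitz on $[0,T]\times\T$. Then the following identities hold in integrated form:
\begin{align*}
\frac d{dt}\int y|\Psi|^2&=\int\pa_ty\,|\Psi|^2+2\sum_k\int\nabla_ky\cdot\mathbf J_k,\\
\frac d{dt}\sum_k\int V\cdot\mathbf J_k&=\sum_k\int\Big(\pa_tV\cdot\mathbf J_k+2S\nabla_k\Psi\cdot\nabla_k\overline\Psi+\frac12\nabla\dv V\cdot\nabla_k|\Psi|^2\Big)\\
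&\qquad-\sum_{k<l}\E\big[(V(x_k)-V(x_l))\cdot\nabla U_{kl}(x_k-x_l)\big].
\end{align*}
\end{lemma}

\begin{proof}
By \eqref{soft}, all terms are continuous in the form norm. By density, mollification and dominated convergence, we may assume that $\Psi^0\in D(H_N^2)$ and that $y,V$ are smooth. The first identity follows by testing the equation with $y\Psi$.

For the second we may freeze $V$ in time. Let $\Phi_s$ be the flow of $V$, acting on all the particles, and let $T_s\Psi:=(\det D\Phi_s)^{1/2}\Psi\circ\Phi_s$. This unitary group has generator $B=\sum_k(V\cdot\nabla_k+\frac12\dv V)$. We have $\sum_k\int V\cdot\mathbf J_k=\Im\langle\Psi,B\Psi\rangle$, whose time derivative is $2\Re\langle H_N\Psi,B\Psi\rangle$. By \eqref{soft}, $T_s$ is bounded on the form domain, uniformly for $|s|\le1$. With $\mathsf h_s:=\mathsf h(T_s\cdot,T_s\cdot)$,
\[
\langle T_s\Psi-\Psi,H_N\Psi\rangle-\langle H_N\Psi,T_{-s}\Psi-\Psi\rangle=(\mathsf h_s-\mathsf h)(\Psi,T_{-s}\Psi).
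\]
We divide by $s$ and let $s\to0$. After a change of variables, dominated convergence shows that $s^{-1}(\mathsf h_s-\mathsf h)(\Psi,\cdot)$ converges in the dual of the form domain. Moreover $T_{-s}\Psi\rightharpoonup\Psi$ in the form domain. Thus $2\Re\langle H_N\Psi,B\Psi\rangle=\frac d{ds}\mathsf h_s(\Psi,\Psi)|_{s=0}$, which is the stated expression.
\end{proof}

We shall use the two-species quantum de Finetti theorem \cite[Section 3]{MNO}; see \cite{LNR} for one species.

\begin{thmA}
Let $\Psi_N$ be states such that $\gamma_1[\Psi_N]$ and $\gamma_2[\Psi_N]$ are relatively compact in trace norm. There are a subsequence and a probability measure on the pairs $(\phi_1,\phi_2)$ of unit vectors of $L^2(\T)$ with the following property. For all $k,l$, the normalized reduced density matrix of $k$ particles of the first species and $l$ of the second converges in trace norm to the average of $|\phi_1^{\otimes k}\otimes\phi_2^{\otimes l}\rangle\langle\phi_1^{\otimes k}\otimes\phi_2^{\otimes l}|$.
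\end{thmA}

We call the law $\PP$ of $\psi=(\sqrt{m_1}\phi_1,\sqrt{m_2}\phi_2)$ the \emph{limit measure} of the subsequence.

\section{The modulated energy of segregated pairs}\label{sec:mod}

Here $u$ is a regular solution with masses $m_j$, and $g_j\ge0$. Constants may depend on $u$, but not on $t\in[0,T]$. We compare $u(t)$ with an arbitrary element of
\[
\cS:=\Big\{\psi\in H^1(\T,\mathbb C^2):\ \psi_1\psi_2=0\text{ a.e.},\ \int|\psi_j|^2=m_j\Big\}.
\]
For $\psi\in\cS$ we set $r_j:=|\psi_j|$, $J_j:=\Im(\bar\psi_j\nabla\psi_j)$, and
\[
\sigma:=r_1-r_2,\qquad\eta:=\sigma-w,\qquad\xi_j:=\frac{J_j}{r_j}-r_jb_j,
\]
with $\xi_j=0$ where $r_j=0$. Then $r_1=\sigma^+$, $r_2=\sigma^-$, $\big|r_j-|u_j|\big|\le|\eta|$, and
\begin{equation}\label{polar}
\sum_j\Re(\nabla\psi_j\otimes\nabla\bar\psi_j)=\nabla\sigma\otimes\nabla\sigma+\sum_j(\xi_j+r_jb_j)\otimes(\xi_j+r_jb_j)\quad\text{a.e.}
\end{equation}
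The squared distance between $\psi$ and $u(t)$ is measured by
\[
\cD_t(\psi):=\|\eta\|^2+\sum_j\big(\|\xi_j\|_2^2+g_j\|r_j^2-\rho_j\|_2^2\big).
\]
All the estimates below hold on the whole of $\cS$. This matters, because they will be integrated against a measure whose support is not known in advance.

We begin with the common transport field. For $\tau>0$ so small that $\nabla w\ne0$ on $\{|w|\le\tau\}$, let
\[
A:=\frac23\chi\Big(\frac w\tau\Big)w^3\,\frac{(b_1-b_2)\times\nabla w}{|\nabla w|^2}\quad\text{in }\overline Q_1,\qquad
V:=\begin{cases}2b_1-w^{-2}\curl A&\text{in }Q_1\\2b_2&\text{in }Q_2,\end{cases}
\]
and write $D_t:=\pa_t+V\cdot\nabla$.

\begin{lemma}\label{lem:V}
The field $V$ is smooth on each $\overline Q_j$, where it satisfies
\begin{equation}\label{transp}
D_tw=-\tfrac12w\dv V.
\end{equation}
Moreover $V$, $\dv V$ and $S\nabla w\cdot\nabla w$ are continuous across the interface. In particular, $V$ and $\dv V$ are Lipschitz on $[0,T]\times\T$.
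\end{lemma}

\begin{proof}
The field $w^{-2}\curl A$ is smooth on $\overline Q_1$. On $\Gamma(t)$ it equals the tangential part of $2(b_1-b_2)$, which is $2(b_1-b_2)$ itself. Hence $V$ is continuous. Since $\dv(w^2V)=2\dv(w^2b_j)$ in $Q_j$, \eqref{transp} follows from \eqref{mad}. In particular $D_t$ is tangent to the space-time interface.

As $V$ is continuous, the jump of $\pa_kV$ has the form $\mathbf a\,\pa_kw$ for a vector $\mathbf a$. Differentiating \eqref{transp}, we get on either side of the interface
\[
D_t\pa_kw+\pa_kV\cdot\nabla w+\tfrac12\pa_kw\dv V=0.
\]
The first term does not jump, being a tangential derivative of a continuous function. Therefore $\frac32(\mathbf a\cdot\nabla w)\nabla w=0$. The jumps of $\dv V$ and of $S\nabla w\cdot\nabla w$ are multiples of $\mathbf a\cdot\nabla w$, so they vanish.
\end{proof}

The correction $\curl A$ produces a term which looks linear in $\xi_1$. The next lemma shows that it is quadratic.

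\begin{lemma}\label{lem:curl}
Let $B$ be a vector field such that $B/w^3$ is smooth on $\overline Q_1$. For every $\psi\in\cS$,
\[
\Big|\int_{\Omega_1(t)}r_1\,\frac{\curl B}{w^2}\cdot\xi_1\Big|\le\Big(C_0\|B/w^2\|_\infty\|\nabla\eta\|_2+C_B\|\eta\|_2\Big)\|\xi_1\|_2,
\]
where $C_0$ is an absolute constant.
\end{lemma}

\begin{proof}
Let $f:=\psi_1/u_1\in H^1_{\rm loc}(\Omega_1(t))$ and $z:=|f|=r_1/w$. Fix a smooth $\zeta$ with $\zeta=0$ on $[0,\frac14]$ and $\zeta=1$ on $[\frac12,\infty)$, and put
\[
\alpha:=\frac{\zeta(z)}{z^2}\Im(\bar f\nabla f)=\zeta(z)\frac{\xi_1}{r_1}.
\]
This is the pull-back by $f$ of a smooth $1$-form on $\mathbb C$ which is bounded together with its differential. Approximating $f$ by smooth maps, we obtain $\curl\alpha=\zeta'(z)\nabla z\times\xi_1/r_1$ in the sense of distributions. Where $\zeta'(z)\ne0$, we have
\[
r_1\ge\frac w4,\qquad w\le2|\eta|,\qquad w\nabla z=\nabla\eta+(1-z)\nabla w.
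\]
Consequently
\[
|B\cdot\curl\alpha|\le\big(C_0\|B/w^2\|_\infty|\nabla\eta|+C_B|\eta|\big)|\xi_1|.
\]
Since $|\alpha|\le C|\xi_1|/w$ and $|B|\le Cw^3$, a cutoff near $\Gamma(t)$ gives $\int\curl B\cdot\alpha=\int B\cdot\curl\alpha$. Finally,
\[
|r_1\xi_1-w^2\alpha|=w\,|z-\zeta(z)/z|\,|\xi_1|\le Cw|z-1||\xi_1|\le C|\eta||\xi_1|,
\]
and $w^{-2}\curl B$ is bounded. The claim follows.
\end{proof}

Since $\|A/w^2\|_\infty\le C\tau$, we can fix $\tau$ from now on so that $C_0\|A/w^2\|_\infty\le\frac12$. Let $\omega_j:=\vartheta_j+V\cdot b_j$, a Lipschitz function. We define
\begin{align*}
\cF_t(\psi)&:=E(\psi)+\sum_j\int\big(\omega_jr_j^2-V\cdot J_j\big),\qquad\qquad\cM_t(\psi):=\sum_j\|r_j^2-\rho_j\|_{-3}^2,\\
\cF'_t(\psi)&:=\sum_j\int\Big(-2S\nabla\psi_j\cdot\nabla\bar\psi_j-\frac12\nabla\dv V\cdot\nabla r_j^2-\frac{g_j}2r_j^4\dv V\\
&\hspace{5cm}+(2\nabla\omega_j-\pa_tV)\cdot J_j+\pa_t\omega_j\,r_j^2\Big),\\
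\cM'_t(\psi)&:=4\sum_j\int\nabla G*(r_j^2-\rho_j)\cdot(J_j-\rho_jb_j).
\end{align*}
The primed functionals are the time derivatives suggested by Lemma \ref{lem:bal}. The modulated energy $\cF_t$ need not be minimal at $u(t)$, and the role of $\cM_t$ is to compensate for this.

\begin{lemma}\label{lem:int}
For every $\delta>0$ there is $C_\delta$ such that $\|\eta\|_2^2\le\delta\|\eta\|^2+C_\delta\cM_t(\psi)$ on $\cS$.
\end{lemma}

\begin{proof}
Let $f:=\sigma|\sigma|-w|w|=(r_1^2-\rho_1)-(r_2^2-\rho_2)$. Then $|w|\eta^2\le2f\eta$ and $|f|\le(|\sigma|+|w|)|\eta|$. As the masses are fixed, $\|f\|_{3/2}\le C\|\eta\|$. If $\eta_s$ is a mollification of $\eta$ at scale $s$, then $\|\eta-\eta_s\|_3\le Cs^{1/2}\|\eta\|$ and $\|\eta_s\|_{H^3}\le C_s\|\eta\|$. Hence
\[
\int|w|\eta^2\le Cs^{1/2}\|\eta\|^2+C_s\cM_t(\psi)^{1/2}\|\eta\|.
\]
We also have $\|\eta\|_2^2\le a^{-1}\int|w|\eta^2+C|\{|w|\le a\}|^{2/3}\|\eta\|^2$ for all $a>0$. It suffices to choose first $a$ and then $s$ small.
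\end{proof}

\begin{proposition}\label{prop:mod}
We have $\frac d{dt}\cF_t(u(t))=\cF'_t(u(t))$. There are $K,C>0$ such that for all $\psi\in\cS$
\begin{gather}
\cF_t(\psi)-\cF_t(u(t))+K\cM_t(\psi)\ge\tfrac14\cD_t(\psi),\label{coer}\\
|\cF'_t(\psi)-\cF'_t(u(t))|+K|\cM'_t(\psi)|\le C\,\cD_t(\psi).\label{quad}
\end{gather}
\end{proposition}

\begin{proof}
\emph{Step 1: coercivity.} Let $Y_j:=2b_j-V$. By \eqref{polar},
\begin{equation}\label{Fexp}
\cF_t(\psi)=\cQ(\sigma)+\sum_j\int\Big(|\xi_j|^2+r_jY_j\cdot\xi_j+\frac{g_j}2\big[(r_j^2-\rho_j)^2-\rho_j^2\big]\Big),
\end{equation}
where $\cQ(\sigma):=\int|\nabla\sigma|^2+q_1(\sigma^+)^2+q_2(\sigma^-)^2$. Since $w$ is $C^1$ and $\Delta w=q_jw$ in $\Omega_j(t)$, it is a critical point of $\cQ$ on $H^1(\T)$. By homogeneity $\cQ(w)=0$. As $s\mapsto(s^\pm)^2$ is $C^{1,1}$, it follows that
\[
\cQ(\sigma)\ge\|\nabla\eta\|_2^2-C\|\eta\|_2^2.
\]
Outside $\Omega_j(t)$ we have $r_j\le|\eta|$. In $\Omega_2(t)$ we have $Y_2=0$, and in $\Omega_1(t)$ we have $Y_1=w^{-2}\curl A$. By Lemma \ref{lem:curl} and the choice of $\tau$,
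\[
\cF_t(\psi)-\cF_t(u(t))\ge\tfrac12\cD_t(\psi)-C\|\eta\|_2^2.
\]
Now \eqref{coer} follows from Lemma \ref{lem:int}.

\emph{Step 2: the structure of $\cF'_t$.} Using \eqref{polar} again,
\begin{equation}\label{F'exp}
\cF'_t(\psi)=\cQ'(\sigma)+\sum_j\int\Big(-2S\xi_j\cdot\xi_j+r_jY'_j\cdot\xi_j-\frac{g_j}2\big[(r_j^2-\rho_j)^2-\rho_j^2\big]\dv V\Big),
\end{equation}
where
\begin{align*}
\cQ'(\sigma)&:=\int-2S\nabla\sigma\cdot\nabla\sigma-\sigma\nabla\dv V\cdot\nabla\sigma+q_1'(\sigma^+)^2+q_2'(\sigma^-)^2,\\
Y'_j&:=2\nabla\omega_j-\pa_tV-4Sb_j,\\
q'_j&:=\pa_t\omega_j+(2\nabla\omega_j-\pa_tV-2Sb_j)\cdot b_j-g_j\rho_j\dv V.
\end{align*}
All these coefficients are bounded. In $Q_j$, the last two equations of \eqref{mad} give $\nabla\omega_j=D_tb_j+\sum_l(b_j)_l\nabla V_l$, and \eqref{transp} gives $D_t\rho_j=-\rho_j\dv V$. Substituting, we find
\begin{equation}\label{lie}
Y_j'=D_tY_j-(Y_j\cdot\nabla)V,\qquad q_j'=D_tq_j\qquad\text{in }Q_j.
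\end{equation}
Thus $Y_2'=0$ in $Q_2$. In $Q_1$, the identity $\rho_1Y_1=\curl A$ yields
\[
\rho_1Y_1'=\pa_t\curl A+\curl(\curl A\times V)=\curl A',\qquad A':=D_tA+\sum_lA_l\nabla V_l.
\]
By \eqref{transp}, $A'/w^3$ is smooth on $\overline Q_1$. Arguing as in Step 1, with Lemma \ref{lem:curl} applied to $A'$, we obtain $|\int r_jY_j'\cdot\xi_j|\le C\cD_t(\psi)$.

Next we show that $w$ is a critical point of $\cQ'$. Apply $\Delta$ to \eqref{transp}, and use $\Delta w=q_jw$ together with
\[
\Delta D_tw=D_t\Delta w+2S:\nabla^2w+\Delta V\cdot\nabla w.
\]
Since $2\dv(S\nabla w)=2S:\nabla^2w+(\Delta V+\nabla\dv V)\cdot\nabla w$, the result is
\[
4\dv(S\nabla w)+w\,\Delta\dv V+2w\,D_tq_j=0\qquad\text{in }Q_j.
\]
By \eqref{lie}, this is the Euler--Lagrange equation of $\cQ'$ in each phase. The boundary terms on $\Gamma(t)$ cancel, because $w=0$ there and $S\nabla w\cdot\nabla w$ is continuous. Hence $w$ is critical, $\cQ'(w)=0$, and $|\cQ'(\sigma)|\le C\|\eta\|^2$. This proves the bound for $\cF_t'$ in \eqref{quad}.

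\emph{Step 3: conclusion.} We have $\|r_j^2-\rho_j\|_1\le C\|\eta\|_2$ and $J_j-\rho_jb_j=r_j\xi_j+(r_j^2-\rho_j)b_j$. By \eqref{G}, it follows that $|\cM_t'|\le C\cD_t$. Finally, \eqref{Fexp} and \eqref{F'exp} give
\[
\cF_t(u(t))=-\sum_j\frac{g_j}2\int\rho_j^2,\qquad\cF_t'(u(t))=\sum_j\frac{g_j}2\int\rho_j^2\dv V.
\]
The second expression is the derivative of the first, since $\pa_t\rho_j+\dv(\rho_jV)=0$.
\end{proof}

\section{A lower bound for the many-body energy}\label{sec:low}

Throughout this section $\Psi_N$ are states with $\mathsf h(\Psi_N,\Psi_N)\le CN$. By symmetry $\|\nabla_k\Psi_N\|_2\le C$ for every $k$, so the matrices $\gamma_j[\Psi_N]$ are relatively compact in trace norm. We pass to a subsequence with a limit measure $\PP$. Theorem A has three standard consequences.

\begin{itemize}
\item[(a)] If $L\ge0$ is self-adjoint, then $\liminf\tr(L\gamma_j[\Psi_N])\ge\int\|L^{1/2}\psi_j\|_2^2\,d\PP$. This follows by truncating $L$. In particular $\int\|\psi\|^2d\PP<\infty$.
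\item[(b)] Let $\gamma_N\to\gamma$ be the reduced density matrices of a fixed number of particles, let $f$ be a bounded function of these particles, and let $\pa$ be a first derivative. Then $\tr(f\pa\gamma_N)\to\tr(f\pa\gamma)$. Indeed, if $\Pi$ is a Fourier projection of finite rank, then $f\Pi\pa$ is bounded, while $|\tr(f(1-\Pi)\pa\gamma_N)|^2\le C\tr(f(1-\Pi)\bar f\gamma_N)$. The limit of the right-hand side tends to $0$ as $\Pi\uparrow1$, and the same bound holds for $\gamma$.
\item[(c)] The pair $(\nu_1,\nu_2)$ converges in law, for the weak topology of measures, to $(|\psi_1|^2,|\psi_2|^2)$ with $\psi$ distributed according to $\PP$. Indeed, all joint moments of the variables $\int\varphi\,d\nu_j$ converge.
\end{itemize}

For the interactions we spread each potential over a ball around an isolated particle. This device goes back to Dyson \cite{Dy} and to Lieb and Yngvason \cite{LY}.

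\begin{lemma}\label{lem:pair}
Let $\kappa_N(x,y)\ge0$ vanish for $|x-y|>s_N$, where $s_N\ll N^{-1/3}$. Suppose that $\sup_y\|\kappa_N(\cdot,y)\|_{3/2}=o(N)$, and that $\int\kappa_N(x,y)\,dx$ converges uniformly to a continuous function $c(y)$. Then for $i,j\in\{1,2\}$
\[
\liminf_{N\to\infty}\frac1{N^2}\sum_{k\in I_i}\sum_{l\in I_j\setminus\{k\}}\E\,\kappa_N(x_k,x_l)\ge\int\Big(\int_\T c\,|\psi_i|^2|\psi_j|^2\Big)d\PP.
\]
\end{lemma}

\begin{proof}
Fix $a>0$ and let $R:=aN^{-1/3}$. Let $\mathcal G$ be the set of $l\in I_j$ such that $x_l$ has distance at least $2R$ from all the other particles of species $j$. This condition excludes for $x_l$ a set of volume at most $Ca^3$. By the H\"older and Sobolev inequalities in $x_l$,
\begin{equation}\label{bad}
\E\,\mathbf 1_{\{l\notin\mathcal G\}}\le Ca^2.
\end{equation}
For $k\in I_i$, define $\mathcal G_k\subset I_j\setminus\{k\}$ in the same way after deleting particle $k$. This set contains $\mathcal G\setminus\{k\}$ and does not depend on $x_k$.

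Fix $k$, and regard $f:=|\Psi_N|$ as a function of $x_k$ alone. The balls $B_l:=B_R(x_l)$, $l\in\mathcal G_k$, are disjoint. If $f_l$ is the mean of $f$ on $B_l$, the Sobolev--Poincar\'e inequality gives, for large $N$,
\[
\int_{B_l}\Big(\kappa_N(\cdot,x_l)+\frac1{|B_l|}\Big)(f-f_l)^2\le C\Big(\|\kappa_N(\cdot,x_l)\|_{3/2}+\frac1R\Big)\int_{B_l}|\nabla f|^2=o(N)\int_{B_l}|\nabla f|^2.
\]
We use $f^2\ge(1-\delta)f_l^2-\delta^{-1}(f-f_l)^2$, with $\delta\to0$ slowly, and $|B_l|f_l^2=\int_{B_l}f^2-\int_{B_l}(f-f_l)^2$. Summing over $l\in\mathcal G_k$, we obtain
\[
\frac1N\sum_{l\in I_j\setminus\{k\}}\int\kappa_N(\cdot,x_l)f^2\ge\int\Theta f^2-o(1)\|f\|^2,\qquad\Theta:=\frac1N\sum_{l\in\mathcal G_k}c(x_l)\frac{\mathbf 1_{B_l}}{|B_l|}\le\frac C{a^3}.
\]
Let $\varphi_s\ge0$ be an even mollifier at a fixed scale $s$. Since $\|f^2-\varphi_s*f^2\|_1\le Cs\|f\|^2$, replacing $\Theta$ by
\[
\varphi_s*\Theta=\frac1N\sum_{l\in\mathcal G_k}c(x_l)\varphi_s(\cdot-x_l)+o(1)
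\]
costs at most $Csa^{-3}\|f\|^2$. All errors are uniform in the other variables. We integrate in those variables, sum over $k$ and divide by $N$. Up to an error $Csa^{-3}+o(1)$, the sum in the statement is then at least
\[
\E\,\frac1N\sum_{l\in\mathcal G}c(x_l)(\varphi_s*\nu_i)(x_l)\ge\E\int c\min\{\varphi_s*\nu_i,M\}\,d\nu_j-CMa^2,
\]
for any $M>0$, by \eqref{bad}. We let $N\to\infty$ using (c). Then we let $s\to0$, $a\to0$ and $M\to\infty$, in this order.
\end{proof}

\begin{lemma}\label{lem:seg}
The measure $\PP$ is concentrated on $\cS$.
\end{lemma}

\begin{proof}
Since $\eps_N\to0$ and $N\eps_N\to\infty$, we can choose $s_N$ with
\[
(\eps_N^2/N)^{1/3}\ll s_N\ll\min\{\eps_N,N^{-1/3}\},
\]
and then $Ns_N\to\infty$. For any $\Lambda>0$, the kernel $\kappa_N=\Lambda|B_{s_N}|^{-1}\mathbf 1_{\{|x-y|\le s_N\}}$ satisfies the assumptions of Lemma \ref{lem:pair}. For large $N$ it is bounded by $NW_N(x-y)$, because $W$ is bounded below by a positive constant near $0$. Hence $\Lambda\int\|\psi_1\psi_2\|_2^2\,d\PP\le C$, with $C$ independent of $\Lambda$.
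\end{proof}

With $u$, $V$ and $\omega_j$ as in Section \ref{sec:mod}, we now define the many-body counterparts of the four functionals:
\begin{align*}
F_N(t,\Psi)&:=\frac1N\mathsf h(\Psi,\Psi)+\frac1N\sum_j\sum_{k\in I_j}\int\big(\omega_j|\Psi|^2-V\cdot\mathbf J_k\big),\\
F_N'(t,\Psi)&:=\frac1N\sum_j\sum_{k\in I_j}\int\Big(-2S\nabla_k\Psi\cdot\nabla_k\overline\Psi-\frac12\nabla\dv V\cdot\nabla_k|\Psi|^2+(2\nabla\omega_j-\pa_tV)\cdot\mathbf J_k\\
&\hspace{2.5cm}+\pa_t\omega_j|\Psi|^2\Big)+\frac1N\sum_{k<l}\E\big[(V(x_k)-V(x_l))\cdot\nabla U_{kl}(x_k-x_l)\big],\\
M_N(t,\Psi)&:=\sum_j\E\|\nu_j-\rho_j\|_{-3}^2,\\
M_N'(t,\Psi)&:=4\sum_j\Big(\frac1N\sum_{k\in I_j}\int\nabla G*(\nu_j-\rho_j)(x_k)\cdot\mathbf J_k-\E\int\nabla G*(\nu_j-\rho_j)\cdot\rho_jb_j\Big).
\end{align*}
By \eqref{soft}, each is bounded in absolute value by $C(1+\mathsf h(\Psi,\Psi)/N)$.

\begin{proposition}\label{prop:low}
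We have $\int E\,d\PP<\infty$. There is $\delta_0>0$, depending only on $u$ and the potentials, such that for every $t\in[0,T]$ and $|\delta|\le\delta_0$
\[
\liminf_{N\to\infty}(F_N+\delta F_N')(t,\Psi_N)\ge\int(\cF_t+\delta\cF_t')\,d\PP.
\]
Moreover $M_N(t,\Psi_N)\to\int\cM_t\,d\PP$ and $M_N'(t,\Psi_N)\to\int\cM'_t\,d\PP$.
\end{proposition}

\begin{proof}
The limits of $M_N$ and $M_N'$ follow from Theorem A and (b). So do the limits of all one-particle terms of order at most one. The second order terms of $F_N+\delta F_N'$ have coefficient matrix $1-2\delta S$, which is at least $\frac12$ for small $\delta$. To these we apply (a).

It remains to treat the pair potentials
\[
U_{kl}(x-y)+\delta(V(x)-V(y))\cdot\nabla U_{kl}(x-y).
\]
By \eqref{soft}, they lie between $0$ and $2U_{kl}$ if $\delta_0$ is small. We discard those between different species. Within species $j$, we choose $\ell_N\ll s_N\ll N^{-1/3}$ and keep only $\kappa_N/N$, where
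\[
\kappa_N(x,y):=\big[v_{j,N}(x-y)+\delta(V(x)-V(y))\cdot\nabla v_{j,N}(x-y)\big]\mathbf 1_{\{|x-y|\le s_N\}}.
\]
Then $\|\kappa_N(\cdot,y)\|_{3/2}\le C/\ell_N=o(N)$. The cutoff changes the integral in $x$ by $o(1)$. Integrating by parts and using the continuity of $\dv V$, we find
\[
\int\kappa_N(x,y)\,dx\to g_j(1-\delta\dv V(y))\quad\text{uniformly}.
\]
Lemma \ref{lem:pair} gives the lower bound $\frac{g_j}2\iint(1-\delta\dv V)|\psi_j|^4\,d\PP$, which is exactly the quartic term of $\cF_t+\delta\cF_t'$. The case $\delta=0$ shows that $\int E\,d\PP<\infty$, so all the integrals above are finite.
\end{proof}

\section{Existence of regular solutions}\label{sec:ex}

In this section $g_j\in\R$, and $\Gamma$, $\Omega_j$ refer to the initial pair $u^0$. Let $d$ be the signed distance from $\Gamma$, let $\pi$ be the nearest point projection, and let $\nu:=\chi(d/d_0)\nabla d$ with $d_0$ small. For a small real function $h$ on $I\times\Gamma$, where $I=[0,T_0]$, the map
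\[
X(t,x):=x+h(t,\pi x)\,\nu(x)
\]
is a diffeomorphism of $\T$ at each time. For short times, the regular families starting from $u^0$ are exactly those of the form
\begin{equation}\label{chart}
u_j\circ X=u_j^0e^{f_j},\qquad f_j\in C^\infty(I\times\overline\Omega_j,\mathbb C),\qquad\Re f_1=\Re f_2\ \text{ on }I\times\Gamma,
\end{equation}
with $h,f_1,f_2$ vanishing at $t=0$. We write $\mathcal E_j(u_j):=i\pa_tu_j+\Delta u_j-g_j|u_j|^2u_j$. A function is \emph{flat} if it vanishes to infinite order at $t=0$.

We use the Nash--Moser theorem with quadratic error, in the terminology of Hamilton \cite[Part III, Theorem 3.3.1]{Ha}.

\begin{thmB}
Let $\mathsf F,\mathsf G,\mathsf H$ be tame Fr\'echet spaces. Let $\cA$ be a smooth tame map from a neighborhood of $(y_0,e_0)\in\mathsf F\times\mathsf G$ to $\mathsf H$, with $\cA(y_0,e_0)=0$. Suppose that there are smooth tame maps $\mathcal R(y,e)F$, linear in $F\in\mathsf H$, and $\mathcal B(y,e)\{\cdot,\cdot\}$, bilinear, such that
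\[
D_y\cA(y,e)\,\mathcal R(y,e)F=F+\mathcal B(y,e)\{\cA(y,e),F\}.
\]
Then for every $e$ near $e_0$ the equation $\cA(y,e)=0$ has a solution.
\end{thmB}

Let $u^0$ be compatible, and let $y^a=(h^a,f_1^a,f_2^a)$ represent a regular family with flat errors. We extend these errors to a pair $e^a$ of flat smooth functions on $I\times\T$. We take
\begin{itemize}
\item $\mathsf F$ to be the space of flat triples $(h,f_1,f_2)$ satisfying the linear constraint in \eqref{chart};
\item $\mathsf G$ and $\mathsf H$ to be the spaces of pairs of flat smooth complex functions on $I\times\T$ and on $I\times\overline\Omega_j$, respectively.
\end{itemize}
They are graded by the parabolic norms $|\cdot|_n$ of $H^{n/2}_tL^2_x\cap L^2_tH^n_x$.

These spaces are tame. For functions on a space-time torus this follows from a dyadic Fourier decomposition. Seeley's extension operator \cite{Se}, applied in $t$ and in $d$, exhibits our spaces of flat functions as tame direct summands of that one. Functions on $\Gamma$ are extended along the normals. The constraint is imposed by the tame projection $f_1\mapsto f_1-\chi(d/d_0)\Re(f_1-f_2)\circ\pi$.

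For $y\in\mathsf F$ small, let $X$ and $u_j$ correspond to $y^a+y$, and set
\[
\cA_j(y,e):=(\mathcal E_j(u_j)-e_j)\circ X.
\]
By the chain rule and the interpolation inequalities for $|\cdot|_n$, the map $\cA$ is smooth tame. Moreover $\cA(0,e^a)=0$. Following Alinhac \cite{Al}, we express its derivative in the direction $\dot y$ through the Eulerian variation $\dot u_j$, defined by
\begin{equation}\label{good}
\dot u_j\circ X=(u_j\circ X)\dot f_j-\dot X\cdot(\nabla u_j)\circ X,\qquad\dot X=(\dot h\circ\pi)\,\nu.
\end{equation}
This gives
\begin{equation}\label{DA}
D_y\cA_j\,\dot y=\mathcal L_j(y)\dot y+\dot X\cdot(DX)^{-T}\nabla\cA_j,\qquad\mathcal L_j(y)\dot y:=\big(D\mathcal E_j(u_j)\dot u_j\big)\circ X.
\end{equation}

\begin{lemma}\label{lem:lin}
For $y$ near $0$, the operator $\mathcal L(y):\mathsf F\to\mathsf H$ is invertible, and $(y,F)\mapsto\mathcal L(y)^{-1}F$ is smooth tame.
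\end{lemma}

\begin{proof}
\emph{Step 1: reduction to a symmetric problem.} With $s_j=u_j/w$, define
\[
z:=(\det DX)^{1/2}(\dot u_j/s_j)\circ X\quad\text{on }I\times\overline\Omega_j.
\]
By \eqref{good}, both traces of $z$ on $\Gamma$ equal $-(\det DX)^{1/2}\dot h\,\nu\cdot(\nabla w)\circ X$, which is real. Let $\mathbf n$ be the unit normal of $\Gamma(t)$. Differentiating \eqref{good} in this direction, in Eulerian variables, we get on $\Gamma(t)$
\[
\dot f_j=\frac{\pa_{\mathbf n}\dot u_j}{\pa_{\mathbf n}u_j}+\mathbf n\cdot\pa_{\mathbf n}\dot X+\frac{\dot X\cdot(\nabla^2u_j)\mathbf n}{\pa_{\mathbf n}u_j}.
\]
The middle term does not depend on $j$, and the last is a multiple of $\dot h$. Also $\pa_{\mathbf n}u_j=s_j\pa_{\mathbf n}w$, and $\pa_{\mathbf n}s_j/s_j$ is imaginary. Let $a:=(DX)^{-1}(DX)^{-T}$, and denote jumps by brackets. It follows that $\dot y\mapsto z$ is a bijection from $\mathsf F$ onto the flat, piecewise smooth functions with
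\begin{equation}\label{trans}
[z]=0,\qquad\Im z=0,\qquad\Re[a\nabla z\cdot\nu]=c_3z\qquad\text{on }I\times\Gamma,
\end{equation}
for a real coefficient $c_3$. The inverse map is tame, since it only involves traces and division by $w\circ X$.

The operator $i\pa_t+\Delta$ is formally symmetric, and $\dot u_j\mapsto z$ is unitary. Hence, after multiplication by $(\det DX)^{1/2}/(s_j\circ X)$, the equation to be solved reads
\begin{equation}\label{lin}
i\pa_tz+\dv(a\nabla z)+i\big(\mathbf b\cdot\nabla z+\tfrac12z\dv\mathbf b\big)+c_1z+c_2\Re z=F\quad\text{in }I\times\Omega_j.
\end{equation}
All the coefficients are real, smooth on each side, and smooth tame functions of $y$.

Let $\cV:=\{z\in H^1(\T,\mathbb C):\Im z=0\text{ on }\Gamma\}$ and $(z,\zeta):=\Re\int z\bar\zeta$. With the appropriate orientation of the jump, the weak form of \eqref{trans}--\eqref{lin} is
\begin{equation}\label{weak}
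(i\pa_tz,\zeta)=\mathsf q_t(z,\zeta)+(F,\zeta)\qquad\text{for all }\zeta\in\cV,
\end{equation}
where
\[
\mathsf q_t(z,\zeta):=\Re\int a\nabla z\cdot\nabla\bar\zeta+\frac12\Im\int\mathbf b\cdot(\bar\zeta\nabla z-z\nabla\bar\zeta)-(c_1z+c_2\Re z,\zeta)+\int_\Gamma c_3z\zeta.
\]
The first order term leaves no boundary contribution, because $z\bar\zeta$ is real on $\Gamma$. The form $\mathsf q_t$ is symmetric, and $\mathsf q_t(z,z)\ge c\|z\|^2-C\|z\|_2^2$.

\emph{Step 2: the energy estimate.} Let $(\zeta_k)$ be a basis of the real Hilbert space $\cV$. Since $\cV$ is dense in $L^2$, the functionals $(iz,\zeta_k)$ separate points. By compactness of $\cV\subset L^2$, there is $k_0$ such that for all large $m$
\begin{equation}\label{gard}
\|z\|^2\le C\mathsf q_t(z,z)+C\sum_{k\le k_0}\big((i-\tfrac1m)z,\zeta_k\big)^2\qquad\text{on }\cV.
\end{equation}
We solve \eqref{weak} on the span of $\zeta_1,\dots,\zeta_m$, with $z(0)=0$ and with $i$ replaced by $i-\frac1m$. This is a nondegenerate linear ODE. Testing with $\pa_tz$ gives
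\[
\frac d{dt}\Big(\frac12\mathsf q_t(z,z)+(F,z)\Big)\le\frac12(\pa_t\mathsf q_t)(z,z)+(\pa_tF,z).
\]
Testing with $\zeta_k$ bounds the derivative of $((i-\frac1m)z,\zeta_k)$ by $C(\|z\|+\|F\|_{\cV^*})$. By \eqref{gard}, for every source with values in $\cV^*$ that vanishes at $t=0$,
\begin{equation}\label{energy}
\|z(t)\|^2\le C\int_0^t\big(\|z\|^2+\|\pa_tF\|_{\cV^*}^2\big).
\end{equation}
The same computation without $\frac1m$ proves uniqueness of smooth solutions.

\emph{Step 3: tame estimates.} Put $\Lambda_n:=1+|y|_{n+r}$. We fix $r$ so large that $C_n\Lambda_n$ bounds uniformly all derivatives of the coefficients of parabolic order at most $n+2$, and we keep $|y|_r$ small. Let $\Theta_n:=|F|_{n+2}+\Lambda_n|F|_2$. By interpolation, $\Lambda_n\Theta_{n'}\le C\Theta_{n+n'}$.

The Galerkin solutions are flat. Their derivative $\pa_t^kz$ solves the same problem with source
\[
\pa_t^kF+\sum_{l<k}\binom kl(\pa_t^{k-l}\mathsf q_t)(\pa_t^lz,\cdot).
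\]
We apply \eqref{energy} and Gronwall's lemma, which also absorbs the term $k(\pa_t\mathsf q_t)(\pa_t^kz,\cdot)$ in the derivative of this source. By induction on $k$,
\[
\sup_I\|\pa_t^kz\|\le C_k\Big(|F|_{2k+2}+\sum_{l<k}\Lambda_{2(k-l)}\sup_I\|\pa_t^lz\|\Big)\le C_k\Theta_{2k}.
\]
Letting $m\to\infty$, we obtain a flat solution $z\in C^\infty(I,\cV)$ with the same bounds.

Now differentiate \eqref{weak} $k$ times in $t$, and fix the time. Then $\Im\pa_t^kz$ solves a Dirichlet problem for $\dv(a\nabla\cdot)$ in each $\Omega_j$, and $\Re\pa_t^kz$ solves a transmission problem for the same operator. Let $n_{k,s}:=\sum_j\|\pa_t^kz\|_{L^2(I,H^s(\Omega_j))}$. The usual elliptic estimates, obtained by differentiating tangentially and recovering the normal derivatives from the equation, give for $s\ge2$
\[
n_{k,s}\le C_{k,s}\Big(|F|_{2k+s}+n_{k+1,s-2}+\sum\Lambda_{2(k-k')+s-s'}\,n_{k',s'}\Big).
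\]
The sum runs over $k'\le k$ and $s'\le s$ with $(k',s')\ne(k,s)$. By induction on $2k+s$, and on $s$ when $2k+s$ is fixed, we get $n_{k,s}\le C_{k,s}\Theta_{2k+s}$. Thus $z$ is smooth on each side and satisfies a tame estimate.

The inverse is continuous by the identity
\[
\mathcal L(y)^{-1}-\mathcal L(\tilde y)^{-1}=\mathcal L(y)^{-1}(\mathcal L(\tilde y)-\mathcal L(y))\mathcal L(\tilde y)^{-1}.
\]
A tame inverse of a smooth tame family of linear isomorphisms is smooth tame \cite[Part II, Theorem 3.1.1]{Ha}.
\end{proof}

\begin{proof}[Proof of the existence statements in Theorem \ref{thm:ex}]
($i$) The last term in \eqref{DA} is bilinear in $\cA$ and $\dot y$. Hence Theorem B applies with $\mathcal R=\mathcal L^{-1}$. Let $e^T(t):=e^a(t-T)$ for $t\ge T$, and $e^T(t):=0$ for $t\le T$. Since $e^a$ is flat, $e^T\to e^a$ in $\mathsf G$ as $T\downarrow0$. For small $T$ we therefore find $y$ with $\cA(y,e^T)=0$. The corresponding family \eqref{chart} is a regular solution on $[0,T]$.

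($ii$) Take $h=tc$, and pull the equations back by $X$. The surface $I\times\Gamma$ is noncharacteristic, so the Cauchy data $\hat u_j=0$, $\pa_\nu\hat u_j=\pa_\nu u_j^0$ determine a formal solution in powers of $d$. By Borel's lemma, there are smooth functions $\hat u_j$ with these data which solve the equations up to $O(d^\infty)$.

Since $\hat u_j(0)-u_j^0=O(d^2)$, the pairs
\[
\tilde u_j^0:=u_j^0+\chi(d/s)\big(\hat u_j(0)-u_j^0\big)
\]
converge to $u^0$ in $C^1$ as $s\to0$, and they are regular for small $s$. A small modification away from $\Gamma$ restores the masses.

Starting from $\tilde u_j^0$, the pulled-back equation determines formal time derivatives at $t=0$. The one of order $k\ge1$ agrees with $\pa_t^k\hat u_j(0)$ up to $O(d^\infty)$, so it is $O(d^2)$. It can thus be written as $d\,\tilde u_j^0\phi_{j,k}$ with $\phi_{j,k}$ smooth. By Borel's lemma, choose $\phi_j$ with $\phi_j(0)=0$ and $\pa_t^k\phi_j(0)=\phi_{j,k}$. Then $u_j\circ X=\tilde u_j^0(1+d\phi_j)$ defines, for small times, a regular family with flat errors. So $\tilde u^0$ is compatible. For the solution constructed in ($i$), the function $h-tc$ is flat, and therefore the initial speed is $c$.
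\end{proof}

\section{Completion of the proof of the main results}\label{sec:end}

\begin{proof}[Proof of Theorem \ref{thm:main}]
\emph{Well prepared states exist.} Let $u_j^s$ be the multiple of $(1-s/|u_j(0)|)^+u_j(0)$ by the positive constant which gives it mass $m_j$. Then $u^s\to u(0)$ in $H^1$ as $s\to0$, and the supports of $u_1^s$ and $u_2^s$ are at positive distance. Consider the product state with orbitals $u_j^s/\sqrt{m_j}$. The last sum in \eqref{H} contributes at most $C_sN\eps_N^{p-2}$ to its energy per particle, and this tends to $0$ by (H2). The other terms converge to $E(u^s)$. It suffices to let $s\to0$ slowly with $N$.

\emph{The Gronwall inequality.} Let now $\Psi_N^0$ be any well prepared states, and define
\[
e_N(t):=F_N(t,\Psi_N(t))-\cF_t(u(t))+KM_N(t,\Psi_N(t)).
\]
By conservation of energy, Lemma \ref{lem:bal} and Proposition \ref{prop:mod}, the functions $e_N$ are uniformly bounded and uniformly Lipschitz. For almost every $t$,
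\[
\dot e_N(t)=F_N'(t,\Psi_N(t))-\cF_t'(u(t))+KM_N'(t,\Psi_N(t)).
\]
The limits of $\gamma_j[\Psi_N^0]$ have rank one. So every limit measure of $\Psi_N^0$ is concentrated on the pairs $(c_1u_1(0),c_2u_2(0))$ with $|c_j|=1$. By (b), (c) and the convergence of the energy, $e_N(0)\to0$.

Fix $\Lambda\ge\max\{1/\delta_0,4C\}$, with $C$ as in \eqref{quad}, and fix a time $t$ at which the formula for $\dot e_N$ holds for all $N$. Take a subsequence which realizes $\liminf(\Lambda e_N(t)-\dot e_N(t))$ and along which $\Psi_N(t)$ has a limit measure $\PP$. Proposition \ref{prop:low} with $\delta=-1/\Lambda$ shows that this lower limit is at least
\[
\int\Big(\Lambda\big[\cF_t(\psi)-\cF_t(u(t))+K\cM_t(\psi)\big]-\big[\cF_t'(\psi)-\cF_t'(u(t))+K\cM_t'(\psi)\big]\Big)d\PP(\psi).
\]
By Lemma \ref{lem:seg}, \eqref{coer} and \eqref{quad}, the integrand is nonnegative $\PP$-almost everywhere. Hence $(\dot e_N-\Lambda e_N)^+\to0$ almost everywhere in $[0,T]$, along the full sequence. By dominated convergence,
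\begin{equation}\label{final}
\sup_{[0,T]}e_N\le e^{\Lambda T}\Big(|e_N(0)|+\int_0^T(\dot e_N-\Lambda e_N)^+\Big)\to0.
\end{equation}

\emph{Identification of the limit.} It is enough to prove ($i$) and ($ii$) along every subsequence of times $t_N\to t$ for which $\Psi_N(t_N)$ has a limit measure $\PP$. The coefficients $V,\omega_j,\rho_j$ are Lipschitz in time, so evaluating them at $t$ changes $e_N(t_N)$ by $o(1)$. By Proposition \ref{prop:low} with $\delta=0$, \eqref{coer} and \eqref{final},
\[
\frac14\int\cD_t\,d\PP\le\liminf e_N(t_N)\le0.
\]
Thus $|\psi_j|^2=\rho_j(t)$ and $J_j=\rho_j(t)b_j(t)$ for $\PP$-almost every $\psi$. Together with (b) and (c), this proves ($i$). Moreover $\psi_j/u_j(t)$ is unimodular and has zero gradient in $\Omega_j(t)$. If $\Omega_j(0)$ is connected, then so is $\Omega_j(t)$, and the quotient is constant. Then $|\psi_j\rangle\langle\psi_j|=|u_j(t)\rangle\langle u_j(t)|$ almost surely, and ($ii$) follows from Theorem A.
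\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The dilation $x\mapsto x/L$ turns $L^2\mathbb H$ into $H_N$, with $v_j=0$ and $\eps_N=1/L$. The condition on $\eps_N$ in (H2) becomes $L\ll N\ll L^{p-2}$. It holds because $N\sim\varrho L^3$ and $p>5$.
\end{proof}

\begin{proof}[Proof of uniqueness in Theorem \ref{thm:ex}]
After rescaling $u$ and $g_j$, we may assume that the total mass is $1$. Choose potentials and scales satisfying (H1) and (H2) with $\int v_j=g_j$, for instance multiples of $(1+|x|^2)^{-3}$. Two regular solutions with the same initial value have the same well prepared states. By Theorem \ref{thm:main}($i$), they have the same densities and currents, and hence the same $w$ and the same $b_j$ in $Q_j$. By \eqref{mad} they also have the same $\vartheta_j$. Their phases agree at $t=0$, so the two solutions coincide.
\end{proof}

\end{document}
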